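\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bF}{{\mathbb F}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\iso}{\buildrel{\sim}\over{\longrightarrow}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Crys}{Crys}
\DeclareMathOperator{\Osc}{Osc}
\DeclareMathOperator{\tp}{top}

\newtheorem{Th}{Theorem}
\newtheorem{pr}{Proposition}[section]
\newtheorem{lm}[pr]{Lemma}
\newtheorem{cor}[pr]{Corollary}
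\theoremstyle{definition}
\newtheorem{rem}[pr]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Noncommutative lifts of symplectic varieties]
{The canonical noncommutative lift of an exact symplectic variety in
characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the canonical quantization of an exact symplectic variety $X$ in
odd characteristic, taken at the value $1$ of the Planck constant, has a
canonical flat lift to the ring of Witt vectors, even when $X$ itself has no
lift. For the cotangent bundle of a variety $Y$ this lift is the category of
crystals on $Y$. Exact symplectomorphisms and exact Lagrangian subvarieties with
a square root of the canonical bundle lift with it.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Quantizations in characteristic $p$.}\label{intro.charp}
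Fix an odd prime $p$. The letter $k$ stands for a perfect field of characteristic
$p$, with Witt vectors $W=\varprojlim W_m$, and $R$ stands for a commutative ring
with $p^mR=0$. The Frobenius twist of a scheme $X$ over a base of characteristic
$p$ is written $X'$.

Let $(X,\omega)$ be a smooth symplectic variety over $k$ with a restricted
structure, that is, a section $[\eta]$ of $\Omega^1_X/d\cO_X$ with
$d[\eta]=\omega$. Bezrukavnikov and Kaledin \cite{bk} discovered that $X$ has, at
least locally, quantizations over $k[[h]]$ which become Azumaya algebras over
$\cO_{X'}((h))$ once $h$ is inverted. Bogdanova and Vologodsky \cite{bv} expressed
their Brauer classes in terms of differential operators. With Kubrak and Travkin
\cite{bktv} they then attached to $(X,[\eta])$ a canonical family of categories
over $\bP^1$, whose fiber at $h=0$ is $\QCoh(X)$.

The fiber at $h=1$ is the category of modules over an Azumaya algebra
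$\cD_{X,[\eta]}$ on $X'$, a central reduction of the algebra of crystalline
differential operators. Such a module is a quasi-coherent sheaf on $X$ which
carries, for each local representative $\eta$ of $[\eta]$, a flat connection
$\nabla^\eta$, subject to the rules
\begin{equation}\label{Deta}
(\nabla^\eta_\xi)^p-\nabla^\eta_{\xi^{[p]}}=\eta(\xi)^p,
\qquad \nabla^{\eta+df}=\nabla^\eta+df .
\end{equation}

These constructions are built from Frobenius neighborhoods and $p$-centers, and so
they stop at characteristic $p$. Much of their interest, however, comes from
problems in characteristic $0$, such as derived equivalences for symplectic
resolutions or the conjectures in \cite{bkk} and \cite{ko}, where the way back
from characteristic $p$ has to be found separately in each case. The goal of this
paper is to show that the quantization itself lifts to $W$, canonically and
without any lift of $X$ being given.

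\subsection{Crystals as a lift of the cotangent bundle.}\label{intro.crys}
One instance of this phenomenon is classical. Let $Y$ be smooth over $R/pR$. If
$U\to Y$ is \'etale and $x=(x_1,\dots,x_n)$ are \'etale coordinates on $U$, let
$U_x$ be the unique lift of $U$ to an \'etale scheme over $\bA^n_R$, and let
$D_{U_x}$ be its sheaf of crystalline differential operators. By a \emph{crystal}
on $Y/R$ we mean the following data, compatible with \'etale localization:
\begin{itemize}
\item a quasi-coherent $D_{U_x}$-module $M_x$ for every $(U,x)$;
\item a $g^*$-semilinear isomorphism $\epsilon_g\colon M_{x'}\iso M_x$ for every
lift $g\colon U_x\to U_{x'}$ of the identity of $U$.
\end{itemize}
We require that $\epsilon_g\epsilon_{g'}=\epsilon_{g'g}$, and that
$\epsilon_g=\sum_l \delta^l\partial^l/l!$ if $x'=x$ and $g^*x=x+\delta$. The sum is
finite because $p$ is odd, so the quasi-nilpotence condition of \cite{bo} is not
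needed, and we do not impose it. Denote this category by $\Crys(Y/R)$.

By \cite{bmr}, $\Crys(Y/k)$ is the category of modules over an Azumaya algebra on
the cotangent bundle $\bT^*_{Y'}$. Thus the categories $\Crys(Y/W_m)$ form a
noncommutative lift of the twisted cotangent bundle. It exists even if $Y$, and
hence $\bT^*_Y$, does not lift to $W_2$. The definition uses the projection
$\bT^*_Y\to Y$ at every step. We shall see that the result is independent of this
projection, and that it makes sense when there is no projection at all.

\subsection{Exact symplectic schemes.}
An \emph{exact symplectic scheme} over a ring is a smooth scheme $X$ of relative
dimension $2n$ together with a $\bG_a$-torsor $P\to X$ and a connection form
$\theta$ on $P$ whose curvature $\omega$ is nondegenerate. So a local section $t$
of $P$ gives a primitive $t^*\theta$ of $\omega$, and
$(t+f)^*\theta=t^*\theta+df$. In characteristic $p$ these primitives define a
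restricted structure $[\eta]$. An \'etale morphism of exact symplectic schemes is
an \'etale map together with an identification of the torsors with connection.

Any global primitive $\eta$ of a symplectic form gives an example, with
$P=X\times\bG_a$ and $\theta=dt+\eta$. This covers cotangent bundles, all affine
restricted symplectic varieties, and all symplectic varieties with a
$\bG_m$-action for which $\omega$ has weight prime to $p$, for instance conical
symplectic resolutions of such weight.

A \emph{Darboux chart} on an \'etale $X$-scheme $U$ is a triple $\alpha=(x,y,t)$,
where $t$ is a section of $P$ over $U$ and $x,y$ are $n$-tuples of functions with
$$t^*\theta=y\cdot dx:=\textstyle\sum_i y_i\,dx_i .$$
The map $(x,y)\colon U\to\bA^{2n}$ is then \'etale. If $p$ is nilpotent on the
base, Darboux charts cover $X$ (Lemma \ref{darboux}).

For $h\in R$, the structure sheaf of any \'etale scheme over $\bA^{2n}_R$ carries
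the product
\begin{equation}\label{star}
f*_hg=\sum_{l\in\bZ_{\geq0}^n} l!\,h^{|l|}\,
\partial_y^{[l]}f\cdot\partial_x^{[l]}g ,
\end{equation}
where $\partial^{[l]}$ denotes the divided derivative. The sum is finite, since
$l!=0$ in $R$ for almost all $l$. For $\bA^{2n}_R$ itself and $h=1$ one obtains
the Weyl algebra $A_n(R)$.

\subsection{Main result.}
\begin{Th}\label{main}
To every exact symplectic scheme $X$ over $R/pR$ one can attach a stack
$\cQ_{X/R}$ of $R$-linear abelian categories on the \'etale site of $X$. It is
functorial for \'etale morphisms of exact symplectic schemes, commutes with base
change in $R$, and has the following properties.
\begin{itemize}
\item[(i)] Let $(x,y,t)$ be a Darboux chart on $U$, and let $\widetilde U$ be the
lift of $U$ to an \'etale scheme over $\bA^{2n}_R$. Then $\cQ_{X/R}|_U$ is
canonically equivalent to the stack of quasi-coherent modules over the flat
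$R$-algebra $(\cO_{\widetilde U},*_1)$.
\item[(ii)] If $pR=0$, there is a canonical $\cO_{X'}$-linear equivalence
$\Mod(\cD_{X,[\eta]})\iso\cQ_{X/R}$.
\item[(iii)] If $X=\bT^*_Y$, there is an equivalence
$\cQ_{X/R}(X)\iso\Crys(Y/R)$.
\end{itemize}
\end{Th}

Here a module is called quasi-coherent if locally it is the cokernel of a map of
free modules. Commutation with a base change $R\to R_1$ means that the category
attached to $X\otimes_RR_1$ is the category of $R_1$-modules in $\cQ_{X/R}(X)$.

For $X$ over $k$, the stacks $\cQ_{X/W_m}$ therefore form a flat lift of
$\Mod(\cD_{X,[\eta]})$ to $W$, on which every automorphism of $(X,P,\theta)$ acts.
Here are two consequences whose statements do not involve the construction.

\begin{cor}\label{cor.affine}
If $X$ is an affine exact symplectic variety over $k$, then the Azumaya algebra
$\Gamma(X',\cD_{X,[\eta]})$ has a lift to a flat $p$-adically complete
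$W$-algebra, canonical up to inner automorphisms.
\end{cor}

\begin{cor}\label{cor.crys}
Let $Y$ and $Z$ be smooth over $k$. Suppose that some isomorphism
$\bT^*_Y\cong\bT^*_Z$ identifies the Liouville forms up to an exact form. Then
$\Crys(Y/W_m)$ and $\Crys(Z/W_m)$ are equivalent for every $m$.
\end{cor}

\begin{rem}
The lift is sensitive to $(P,\theta)$, and not only to $[\eta]$. For $X=\bA^2_k$
the automorphism $t\mapsto t+x^p$ of $P$ is invisible on $(X,[\eta])$. It acts on
$A_1(W_2)$ by $y\mapsto y\pm px^{p-1}$, and this automorphism is outer.
\end{rem}

\subsection{The Planck constant.}
When $X$ is given over $R$, the same construction works for an arbitrary value of
$h$.

\begin{Th}\label{family}
To every exact symplectic scheme $X$ over $R$ and every $h\in R$ one can attach a
stack $\cQ_{X,h}$, functorial for \'etale morphisms and commuting with base
change, which on a Darboux chart $U$ is the stack of quasi-coherent
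$(\cO_U,*_h)$-modules. Moreover:
\begin{itemize}
\item[(i)] $\cQ_{X,0}=\QCoh(X)$;
\item[(ii)] if $pR=0$ and $h$ is invertible, then
$\cQ_{X,h}\cong\Mod(\cD_{X,[\eta/h]})$;
\item[(iii)] $\cQ_{X,1}\cong\cQ_{X_0/R}$, where $X_0=X\otimes_RR/pR$. In
particular, $\cQ_{X,1}$ depends only on $X_0$.
\end{itemize}
\end{Th}

Taking $R=W_m[h]$ for all $m$, we see that an exact symplectic formal scheme over
$W$ has a canonical quantization which converges on the whole $p$-adic disc
$|h|\leq1$. Modulo $p$ it has the same fiber at $h=0$, and the same restriction to
$\bG_m$, as the family of \cite{bktv}.

\subsection{Lagrangian subschemes and the Weyl algebra.}
An \emph{exact Lagrangian} in $X$ is a closed subscheme $\Lambda$, smooth of
relative dimension $n$, together with a section $\sigma$ of $P$ over $\Lambda$
such that $\sigma^*\theta=0$.

\begin{Th}\label{lagr}
Let $X$ be an exact symplectic scheme over $R/pR$, let $(\Lambda,\sigma)$ be an
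exact Lagrangian in $X$, and let $\cN$ be a line bundle on $\Lambda$ with an
isomorphism $\cN^{\otimes2}\cong\Omega^n_\Lambda$. These data determine an object
$M_\Lambda$ of $\cQ_{X/R}(X)$, which is flat over $R$ and commutes with base
change. In every Darboux chart, $M_\Lambda/p$ is a vector bundle of rank $p^n$ on
$\Lambda'\subset X'$.
\end{Th}

For instance, every such $\Lambda\subset\bA^{2n}_k$ is the $p$-support, with
multiplicity one, of a canonical $W$-flat module over the completed Weyl algebra
$\widehat A_n(W)=\varprojlim A_n(W_m)$. No lift of $\Lambda$ is needed. This is a
$p$-adic counterpart of the problem, posed by Kontsevich in \cite{ko}, of finding
a holonomic $D$-module in characteristic $0$ with prescribed $p$-supports. Dodd
\cite{do} solved that problem for Lagrangians with $H^1_{dR}=0$ which satisfy a
condition on monodromy. In characteristic $p$, quantizations of Lagrangians were
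constructed in \cite{mu} and \cite{bktv}.

The center of $A_n(k)$ is the polynomial ring on $x_i'=x_i^p$ and $y_i'=y_i^p$.

\begin{cor}\label{cor.weyl}
Let $\varphi$ be a $k$-linear automorphism of $A_n(k)$ whose restriction to the
center preserves $y'\cdot dx'$ up to an exact form. Then $\varphi$ lifts to an
automorphism of $\widehat A_n(W)$.
\end{cor}

For lifts to $W_2$ a necessary and sufficient condition is known: by a theorem of
Lauritzen and Thomsen \cite{lt}, the restriction to the center has to be Poisson.

\subsection{Plan of the proof.}
The algebras (\ref{star}) attached to different Darboux charts have to be glued.
Two charts $\alpha$ and $\beta$ in general position are related by a generating
function $S(x_\alpha,y_\beta)$. We take as the gluing bimodule the sheaf of
expressions
\begin{equation}\label{fio}
a(x_\alpha,y_\beta)\,
\det\Big(\frac{\partial^2S}{\partial x_\alpha\partial y_\beta}\Big)^{1/2}
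e^{S(x_\alpha,y_\beta)/h},
\end{equation}
and we compose such expressions by the method of stationary phase. This is the
calculus of Fourier integral operators \cite{ho}. Over the complex numbers,
quantizations were glued into a stack by Kashiwara \cite{ka} and by Polesello and
Schapira \cite{ps}, and modules attached to Lagrangians were constructed in
\cite{ds}. What has to be added is arithmetic, and it consists of three facts about
Gaussian integrals, collected in Proposition \ref{key}.

First, the stationary phase expansion is defined over $\bZ[\frac12]$, and its
coefficients tend to zero $p$-adically. The usual sum over Feynman graphs hides
this, because its terms have factorials in the denominators. In Morse coordinates
the factorials appear in the numerators instead. So we may give $h$ any value in
$R$.

Second, at $h=1$ a change of the phase by a multiple $f$ of $p$ has the same effect
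as multiplication of the amplitude by $\exp(f)$, although it moves the critical
point. Hence the expressions (\ref{fio}), and their composition, depend only on
$S$ modulo $p$. This is the reason why no lift of $X$ is needed.

Third, modulo $p$ the Gaussian integral is a residue, that is, a value of the
Cartier operator. This identifies the Brauer class. It takes the place of the
Basic Lemma of \cite{bv}, and we use no results on the automorphism group of the
restricted Weyl algebra.

Integrals of the form $\int ae^f$ over a ring were defined by Schwarz and Shapiro
\cite{ss} by means of twisted de Rham cohomology, and they proved that ratios of
such integrals have integral perturbation series. Their definition fixes the
integral up to a factor. For gluing, the factor matters, since it must satisfy the
Fubini theorem exactly. Isomorphisms between certain completions of rings of
differential operators over $W_m$ appear in \cite{do}, and the centers of flat
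noncommutative lifts to $W_m$ are studied in \cite{sv}.

\subsection{Further directions.}
Our results leave several questions open. We assume that $p$ is odd and that $X$
is exact, which for non-affine $X$ is stronger than being restricted. We do not
extend the family of Theorem \ref{family} to $h=\infty$, and we do not compare its
reduction with that of \cite{bktv} on the formal neighborhood of $h=0$. Finally,
all our lifts are $p$-adic formal objects. We make no claim about their
algebraization or about Frobenius structures on them.

\subsection{Plan of the paper.}
Darboux charts and generating functions are the subject of \S\ref{Scharts}. In
\S\ref{Sconstruction} we state Proposition \ref{key} and use it to construct the
stacks of Theorems \ref{main} and \ref{family}. The proposition is proved in
\S\ref{Sgauss}. The reduction modulo $p$ is identified in \S\ref{Smodp}. Cotangent
bundles, Lagrangians and the corollaries are treated in \S\ref{Sapplications}.

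\section{Darboux charts}\label{Scharts}
In this section $X$ is an exact symplectic scheme over a ring $R_0$ in which $p$
is nilpotent. From now on ``locally'' refers to the \'etale topology.

\subsection{The \'etale Darboux lemma.}
For Frobenius neighborhoods of points, the following statement is contained in
\cite{bk}.

\begin{lm}\label{darboux}
Darboux charts exist locally on $X$.
\end{lm}
\begin{proof}
Choose a local section $t$ of $P$ and put $\eta=t^*\theta$. We have to solve the
equation $\eta=y\cdot dx+df$; then $(x,y,t-f)$ is a chart. Suppose that $(x,y,f)$
is an approximate solution for which $dx,dy$ is a basis of $1$-forms. Write its
error as
$$\eta-y\cdot dx-df=b\cdot dx-a\cdot dy .$$
Then
\begin{equation}\label{newton}
(x+a,\ y+b,\ f-a\cdot y)\quad\text{has error}\quad -b\cdot da .
\end{equation}
It follows that, over affine schemes, solutions lift along any nilpotent ideal of
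the base ring. In particular we may assume that $pR_0=0$.

The relative Frobenius $X\to X'$ is then finite locally free. For an $X'$-scheme
$T$ consider the set of solutions $(x,y,f)$ on $X\times_{X'}T$, with differentials
taken relative to $T$. This functor is represented by an affine $X'$-scheme $Z$ of
finite presentation, which is smooth by (\ref{newton}). It suffices to show that
$Z\to X'$ is surjective, for then it has sections locally.

A geometric fiber of $X\to X'$ is the spectrum of a ring
$\kappa[z_1,\dots,z_{2n}]/(z_i^p)$, with maximal ideal $\mathfrak m$. As $p$ is
odd, linear algebra gives an approximate solution with error in
$\mathfrak m^2\Omega^1$. Step (\ref{newton}) replaces an error in
$\mathfrak m^j\Omega^1$ by an error in $\mathfrak m^{2j-1}\Omega^1$. So finitely
many steps produce a solution.
\end{proof}

\subsection{Transversal charts.}
Two charts $\alpha$ and $\beta$ on the same scheme $U$ are \emph{transversal} if
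both $(x_\alpha,y_\beta)$ and $(x_\beta,y_\alpha)$ are \'etale coordinates on $U$.
Note that every chart is transversal to itself. A chart is \emph{adapted} to an
exact Lagrangian $\Lambda$ if $x_\alpha$ restricts to \'etale coordinates on
$\Lambda\times_XU$.

\begin{lm}\label{generic}
Given finitely many charts on $U$ and an exact Lagrangian $\Lambda$, possibly
empty, there exists locally on $U$ a chart transversal to all of them and adapted
to $\Lambda$.
\end{lm}
\begin{proof}
A linear symplectic substitution in $(x,y)$ changes $y\cdot dx$ by the
differential of a quadratic form. So it carries charts to charts, after a
correction of $t$. At a given geometric point of $U$, each of our conditions asks
that $\ker dx$ or $\ker dy$ be complementary to a given Lagrangian subspace. This
defines a nonempty open subset of $\mathrm{Sp}_{2n}$. The intersection of these
subsets has an $\overline\bF_p$-point, and this point lifts to an \'etale
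$R_0$-algebra.
\end{proof}

\subsection{Generating functions.}
For transversal charts $\alpha,\beta$ put
$$S_{\alpha\beta}=t_\alpha-t_\beta+x_\beta\cdot y_\beta,\qquad
\Delta_{\alpha\beta}=\det(\partial y_\alpha/\partial y_\beta).$$
Derivatives of objects with the subscript $\alpha\beta$, including the one in the
last formula, are taken in the coordinates $(x_\alpha,y_\beta)$. The function
$\Delta_{\alpha\beta}$ is invertible, because $(x_\alpha,y_\alpha)$ are
coordinates too. We have
\begin{equation}\label{dS}
dS_{\alpha\beta}=y_\alpha\cdot dx_\alpha+x_\beta\cdot dy_\beta .
\end{equation}

\begin{lm}\label{hess}
Let $\alpha,\beta,\gamma$ be pairwise transversal. Put
$A_1=\partial^2_{y_\beta}S_{\alpha\beta}$,
$A_2=\partial^2_{x_\beta}S_{\beta\gamma}$ and $H=\det(1-A_2A_1)$. Then $H$ is
invertible, and
$$S_{\alpha\gamma}=S_{\alpha\beta}+S_{\beta\gamma}-x_\beta\cdot y_\beta,\qquad
\Delta_{\alpha\gamma}=\Delta_{\alpha\beta}\Delta_{\beta\gamma}/H .$$
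\end{lm}
\begin{proof}
The first formula is immediate. Modulo the forms $dx_\alpha$, equation (\ref{dS})
gives $dx_\beta=A_1\,dy_\beta$ and $dy_\beta=A_2\,dx_\beta+G\,dy_\gamma$, where
$\det G=\Delta_{\beta\gamma}$. Hence $(1-A_2A_1)\,dy_\beta=G\,dy_\gamma$. Since
$dy_\gamma$ is a basis of forms modulo $dx_\alpha$, the function $H$ is invertible
and $\bigwedge dy_\beta=(\Delta_{\beta\gamma}/H)\bigwedge dy_\gamma$. It remains to
use $\bigwedge dy_\alpha=\Delta_{\alpha\beta}\bigwedge dy_\beta
=\Delta_{\alpha\gamma}\bigwedge dy_\gamma$.
\end{proof}

\section{Reduction of the construction to a statement on Gaussian integrals}
\label{Sconstruction}
In this section we list the properties of Gaussian integrals that we need, and
derive from them the existence of the stacks $\cQ_{X/R}$ and $\cQ_{X,h}$.

\subsection{Gaussian integrals.}
Let $B$ be a $\bZ[\frac12]$-algebra and $u=(u_1,\dots,u_N)$. A \emph{Morse series}
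is an element $\Phi\in(u)^2\subset B[[u]]$ whose Hessian determinant at the
origin, denoted by $H_\Phi$, is invertible. Square roots of elements close to $1$
are always given by the binomial series, which has coefficients in
$\bZ[\frac12]$. For a multiple $f=pf_1$ of $p$ in a $p$-adically complete ring we
put $\exp(f)=\sum_j(p^j/j!)f_1^j$. This converges since $p$ is odd, and it does
not depend on $f_1$.

\begin{pr}\label{key}
For all rings $B$ with $p^mB=0$, all $h\in B$ and all Morse series $\Phi$ over
$B$, there are $B$-linear maps $\av{\,\cdot\,}_\Phi\colon B[[u]]\to B$, compatible
with ring homomorphisms, with the following properties.
\begin{itemize}
\item[(a)] The map is surjective and vanishes on $(u)^\nu$, where $\nu$ depends
only on $p^m$ and $N$. For $h=0$ it is evaluation at the origin. For invertible
$h$ it coincides with the map attached to $(\Phi/h,1)$.

\item[(b)] One has $\av{h\,\partial_ia+a\,\partial_i\Phi}_\Phi=0$. If $g$ is a
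change of variables fixing the origin, with Jacobian determinant $J_g$, then
$\av{(a\circ g)J_g}_{\Phi\circ g}=J_g(0)\av{a}_\Phi$.

\item[(c)] For $2n$ variables $(u,v)$ one has
$\av{u^jv^l}_{-u\cdot v}=\delta_{jl}\,l!\,h^{|l|}$.

\item[(d)] Let $\Phi(u,v)$ be a Morse series in two groups of variables, with
$\partial_u^2\Phi(0)$ invertible. Let $c(v)$ be the solution of
$\partial_u\Phi(c(v),v)=0$ with $c(0)=0$. Put $\Psi(v)=\Phi(c(v),v)$ and
$\Phi_v(u)=\Phi(c(v)+u,v)-\Psi(v)$. These are Morse series over $B$ and $B[[v]]$
respectively. If $H(v)=H_{\Phi_v}$, then $H_\Phi=H(0)H_\Psi$ and
$$\av{a}_\Phi=\av{\big(H(v)/H(0)\big)^{-1/2}\av{a(c(v)+u,v)}_{\Phi_v}}_\Psi .$$

\item[(e)] Let $h=1$ and $f\in pB[[u]]$. Let $c\in(pB)^N$ be the unique critical
point of $F=\Phi+f$, and put $\Phi_1(u)=F(c+u)-F(c)$. Then
$$\av{a\exp(f)}_\Phi=\exp(F(c))\,(H_{\Phi_1}/H_\Phi)^{-1/2}\av{a(c+u)}_{\Phi_1}.$$

\item[(f)] Let $h=1$ and $pB=0$. In the ring $B[u]/(u_1^p,\dots,u_N^p)$ there is a
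unique element $e_\Phi$ with $de_\Phi=e_\Phi\,d\Phi$ and $e_\Phi(0)=1$. If $\tp$
denotes the coefficient of $(u_1\cdots u_N)^{p-1}$, then
$$\tp(a\,e_\Phi)=\lambda^N H_\Phi^{(p-1)/2}\av{a}_\Phi$$
for a universal constant $\lambda\in\bF_p^*$. In particular $\av{\,\cdot\,}_\Phi$
vanishes on $(u_1^p,\dots,u_N^p)$.
\end{itemize}
\end{pr}

The proof is given in \S\ref{Sgauss}. We record one consequence now. If
$\Phi=\psi(u)-u\cdot v$ with $\psi\in(u)^2$, and $a$ depends only on $u$, then
\begin{equation}\label{delta}
\av{a}_\Phi=a(0),\qquad \av{v_ia}_\Phi=h\,\partial_ia(0).
\end{equation}
To see this, write $\psi=u\cdot\chi(u)$ with $\chi(0)=0$, substitute
$v\mapsto v+\chi(u)$, and apply (b) and (c).

\subsection{Oscillatory functions.}\label{osc}
We treat two settings at the same time:
\begin{itemize}
\item[(I)] $R_0=R/pR$ and $h=1$;
\item[(II)] $R_0=R$ and $h\in R$ is arbitrary.
\end{itemize}
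Let $I$ be the kernel of $R\to R_0$.

Let $U$ be an $R_0$-scheme with \'etale coordinates $q\colon U\to\bA^N_{R_0}$. As
before, $U_q$ denotes its unique \'etale lift over $\bA^N_R$; it has the same
\'etale site as $U$. Given a function $S$ and an invertible function $\Delta$ on
$U$, we define an invertible $\cO_{U_q}$-module $\Osc(q,S,\Delta)$ as follows. Each
pair of local lifts $\widetilde S,\widetilde\Delta$ to $U_q$ gives a generator,
written $\widetilde\Delta^{1/2}e^{\widetilde S/h}$, and
\begin{equation}\label{relations}
\big((1+f_1)\widetilde\Delta\big)^{1/2}e^{(\widetilde S+f_2)/h}
=(1+f_1)^{1/2}\exp(f_2)\cdot\widetilde\Delta^{1/2}e^{\widetilde S/h},
\qquad f_1,f_2\in I\cO_{U_q}.
\end{equation}
The generators are only symbols: we neither extract a root of $\Delta$ nor divide
by $h$. Sections of these modules can be multiplied in the evident way. The Leibniz
rule defines operators $h\partial_{q_i}$ on $\Osc(q,S,\Delta)$, which multiply the
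generator by $\partial_i\widetilde S+\frac h2\,\partial_i\log\widetilde\Delta$.

Now let $U$ have coordinates $(q,w)$, where $w$ consists of $2r$ functions. A
locally closed subscheme $C\subset U$ is \emph{critical} for $w$ if $q|_C$ is
\'etale, $\partial_wS$ vanishes on $C$, and
$H=(-1)^r\det\partial_w^2S$ is invertible on $C$. In this situation we define a map
$$\int_C dw\colon\ \Osc((q,w),S,\Delta)\big|_C\longrightarrow
\Osc(q,\,S|_C,\,\Delta|_C/H),$$
whose source is the sheaf-theoretic restriction.

Choose local lifts $\widetilde S,\widetilde\Delta$. By Hensel's lemma, the
inclusion of $C$ has a unique lift $C_q\to U_{(q,w)}$ which commutes with $q$ and
along which $\partial_w\widetilde S=0$. For a function $a$ on $U_{(q,w)}$ let
$\hat a\in\cO_{C_q}[[u]]$ be its Taylor expansion in $w$ along this lift. Write
$\hat S,\hat\Delta$ for the expansions of $\widetilde S,\widetilde\Delta$. Then
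$\Phi=\hat S-\hat S(0)$ is a Morse series, and we set
\begin{equation}\label{integral}
\int_Ca\,\widetilde\Delta^{1/2}e^{\widetilde S/h}\,dw
=\av{\hat a\cdot\big(\hat\Delta/\hat\Delta(0)\big)^{1/2}}_\Phi\cdot
\Big(\frac{\hat\Delta(0)}{(-1)^rH_\Phi}\Big)^{1/2}e^{\hat S(0)/h}.
\end{equation}

\begin{lm}\label{fubini}
\begin{itemize}
\item[(i)] The map (\ref{integral}) does not depend on the lifts
$\widetilde S,\widetilde\Delta$.
\item[(ii)] Let $w=(w_1,w_2)$, both groups being of even size. Suppose that
$C_1\subset U$ is critical for $w_1$, and that $C\subset C_1$ is critical for
$w_2$ with respect to $S|_{C_1}$. Then $C$ is critical for $w$, and
$\int_Cdw=\int_Cdw_2\int_{C_1}dw_1$.
\end{itemize}
\end{lm}
\begin{proof}
Independence of $\widetilde\Delta$ follows from the identity
$$\big((1+\hat f_1)/(1+\hat f_1(0))\big)^{1/2}
=(1+\hat f_1)^{1/2}\big/(1+\hat f_1(0))^{1/2}.$$
Independence of $\widetilde S$ is an issue only in setting (I). Replace
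$\widetilde S$ by $\widetilde S+f_2$, and use the notation of Proposition
\ref{key}(e) with $f=\hat f_2$. The lift of $C$ moves to the point $u=c$. So the
integral of $a\widetilde\Delta^{1/2}e^{\widetilde S+f_2}$, computed with the new
lift, is
$$\av{\hat a(c+u)\big(\hat\Delta(c+u)/\hat\Delta(c)\big)^{1/2}}_{\Phi_1}
\Big(\frac{\hat\Delta(c)}{(-1)^rH_{\Phi_1}}\Big)^{1/2}e^{\hat S(0)+F(c)} .$$
Put $b=\hat a\,(\hat\Delta/\hat\Delta(0))^{1/2}$. By (\ref{relations}), the above
expression is the generator that appears in (\ref{integral}) multiplied by
$$\exp(F(c))\,(H_{\Phi_1}/H_\Phi)^{-1/2}\av{b(c+u)}_{\Phi_1}.$$
By (e) this factor equals $\av{b\exp(\hat f_2)}_\Phi$, which is what the old lift
gives for the section $a\exp(f_2)\widetilde\Delta^{1/2}e^{\widetilde S}$. This
proves (i).

For (ii), fix $\widetilde S,\widetilde\Delta$ and compute the outer integral with
the lifts that (\ref{integral}) produces for the inner one. The assertion is then
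Proposition \ref{key}(d).
\end{proof}

\subsection{Composition of kernels.}\label{kernels}
Let $X$ be an exact symplectic scheme over $R_0$. For transversal charts
$\alpha,\beta$ on $U$ put
$$\cK_{\alpha\beta}=
\Osc\big((x_\alpha,y_\beta),S_{\alpha\beta},\Delta_{\alpha\beta}\big),
\qquad \cA_\alpha=\cK_{\alpha\alpha}.$$
The functions $S_{\alpha\alpha}=x\cdot y$ and $\Delta_{\alpha\alpha}=1$ have obvious
lifts. They identify $\cA_\alpha$ with the structure sheaf of $U_{(x,y)}$.

Let $\alpha,\beta,\gamma$ be pairwise transversal. On $U\times U$ take the
coordinates $(x_\alpha,y_\beta)$ on the first factor and $(x_\beta,y_\gamma)$ on
the second. For $k_1\in\cK_{\alpha\beta}$ and $k_2\in\cK_{\beta\gamma}$ set
\begin{equation}\label{comp}
k_1\circ k_2=\int_{C}k_1(x_\alpha,y_\beta)\,e^{-x_\beta\cdot y_\beta/h}\,
k_2(x_\beta,y_\gamma)\;dx_\beta\,dy_\beta ,
\end{equation}
where $C$ is the diagonal. By (\ref{dS}) the derivatives of the total phase in
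$x_\beta$ and $y_\beta$ vanish on $C$. Its Hessian matrix is
$\left(\begin{smallmatrix}A_2&-1\\-1&A_1\end{smallmatrix}\right)$, with
determinant $(-1)^n\det(1-A_2A_1)$. Thus Lemma \ref{hess} says exactly that $C$ is
critical and that $k_1\circ k_2\in\cK_{\alpha\gamma}$.

If $u$ and $v$ denote the increments of $x_\beta$ and $y_\beta$, the Morse series
of this integral is
\begin{equation}\label{phase}
\Phi=\phi(v)+\psi(u)-u\cdot v .
\end{equation}
Here $\phi$ and $\psi$ are the Taylor expansions of the phases of $k_1$ and $k_2$
with the terms of degree at most $1$ removed.

\begin{pr}\label{morita}
\begin{itemize}
\item[(i)] For four pairwise transversal charts the composition is associative.
\item[(ii)] On $\cA_\alpha$ it is the product (\ref{star}). For
$k_1\in\cK_{\alpha\beta}$ one has
$$1\circ k_1=k_1=k_1\circ1,\qquad
y_{\alpha,i}\circ k_1=h\partial_{x_{\alpha,i}}k_1,\qquad
k_1\circ x_{\beta,i}=h\partial_{y_{\beta,i}}k_1 .$$
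\item[(iii)] The bimodules $\cK_{\alpha\beta}$ are invertible, and composition
induces isomorphisms
$\cK_{\alpha\beta}\otimes_{\cA_\beta}\cK_{\beta\gamma}\iso\cK_{\alpha\gamma}$.
\end{itemize}
\end{pr}
\begin{proof}
Let the four charts be $\alpha,\beta,\gamma,\delta$. On $U\times U\times U$
consider the section
$$k_1(x_\alpha,y_\beta)\,e^{-x_\beta\cdot y_\beta/h}\,k_2(x_\beta,y_\gamma)\,
e^{-x_\gamma\cdot y_\gamma/h}\,k_3(x_\gamma,y_\delta).$$
The subscheme $C\times U$ is critical for $(x_\beta,y_\beta)$, and $U\times C$ is
critical for $(x_\gamma,y_\gamma)$. By Lemma \ref{fubini}(ii), both
$(k_1\circ k_2)\circ k_3$ and $k_1\circ(k_2\circ k_3)$ equal the integral of this
section over all $4n$ variables along the small diagonal. This proves (i).

If $\alpha=\beta$ in (\ref{comp}), then $\phi=0$; if $\beta=\gamma$, then $\psi=0$.
So (ii) follows from Proposition \ref{key}(c) and from (\ref{delta}).

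For (iii) we may assume that $U$ is affine. The lifted diagonal is a closed
subscheme of the lift of $U\times U$, and Taylor expansion modulo $(u,v)^\nu$ is
restriction to one of its infinitesimal neighborhoods. So it is surjective on
global functions. By Proposition \ref{key}(a), the map
$$\cK_{\alpha\beta}(U)\otimes_R\cK_{\beta\gamma}(U)\to\cK_{\alpha\gamma}(U)$$
is surjective. Taking $\gamma=\alpha$, we can write $1=\sum_jk_j\circ k_j'$ with
$k_j\in\cK_{\alpha\beta}(U)$ and $k_j'\in\cK_{\beta\alpha}(U)$. By associativity,
$k''\mapsto\sum_jk_j\otimes(k_j'\circ k'')$ is inverse to the map in (iii).
\end{proof}

\begin{lm}\label{qcoh}
If $U$ is affine, global sections give an equivalence between quasi-coherent
$\cA_\alpha$-modules and $\cA_\alpha(U)$-modules.
\end{lm}
\begin{proof}
Let $U_1=U\otimes\bF_p$. The scheme of Witt vectors $W_m(U_1)$ has the same \'etale
site as $U$, because $W_m$ preserves \'etale maps \cite[0.1.5.8]{il}. For
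$M\geq m$ and any coordinates $q$, the ghost map
$$(f_0,\dots,f_{m-1})\longmapsto\textstyle\sum_ip^i\tilde f_i^{\,p^{M-i}},$$
where $\tilde f_i$ are local lifts, is a ring homomorphism
$W_m(\cO_{U_1})\to\cO_{U_q}$. It is functorial in the lift $U_q$, and it makes
$\cO_{U_q}$ a quasi-coherent sheaf on the \'etale site of $W_m(U_1)$. For
$0<j<\nu$ and $M\geq m+\log_p\nu$, the integer $p^i\binom{p^{M-i}}{j}$ is divisible
by $p^m$. So for such $M$ all functions in the image have constant Taylor expansion
modulo terms of degree $\nu$. By Proposition \ref{key}(a), the composition
(\ref{comp}) is $W_m(\cO_{U_1})$-bilinear. Thus $\cA_\alpha$ is a quasi-coherent
algebra on the affine scheme $W_m(U_1)$, and the lemma follows from \'etale
descent.
\end{proof}

\subsection{Gluing.}\label{gluing}
Let $V\to X$ be \'etale. An object of the category $\cQ(V)$ consists of
\begin{itemize}
\item a quasi-coherent $\cA_\alpha$-module $M_\alpha$ for every chart $\alpha$ on
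every \'etale $V$-scheme;
\item a map $\cK_{\alpha\beta}\otimes_RM_\beta\to M_\alpha$ for every transversal
pair, equal to the module structure if $\alpha=\beta$.
\end{itemize}
These data must be compatible with \'etale localization, and the maps must be
associative for every pairwise transversal triple. Morphisms are defined in the
obvious way. The categories $\cQ(V)$ form a stack. By Proposition
\ref{morita}(iii), the induced maps
$\cK_{\alpha\beta}\otimes_{\cA_\beta}M_\beta\to M_\alpha$ are isomorphisms.

Call a subsheaf $\cC$ of the sheaf of charts \emph{sufficient} if, for every finite
set of its sections, including the empty one, there is locally a section of $\cC$
transversal to all of them. The sheaf of all charts is sufficient by Lemmas
\ref{darboux} and \ref{generic}. Let $\cQ^\cC$ be the stack defined as above using
only charts from $\cC$.

\begin{pr}\label{local}
Let $\cC$ be sufficient and $\alpha\in\cC(U)$. Then $M\mapsto M_\alpha$ is an
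equivalence between $\cQ^\cC|_U$ and the stack of quasi-coherent
$\cA_\alpha$-modules. Consequently, the forgetful functor $\cQ\to\cQ^\cC$ is an
equivalence.
\end{pr}
\begin{proof}
Call a finite set $\Sigma$ of sections of $\cC$ over the same scheme a \emph{cone}
if some $\gamma\in\Sigma$ is transversal to all elements of $\Sigma$. Let
$\cQ^\Sigma$ be the category of systems $(M_\beta)_{\beta\in\Sigma}$ as above. The
functor $M\mapsto M_\gamma$ is an equivalence. Its inverse is given by
$M_\beta=\cK_{\beta\gamma}\otimes_{\cA_\gamma}M_\gamma$, with maps induced by
composition; they are associative by Proposition \ref{morita}(i). Since the
bimodules $\cK_{\beta\gamma}$ are invertible, $M\mapsto M_\beta$ is an equivalence
for every $\beta\in\Sigma$.

Hence a quasi-coherent $\cA_\alpha$-module $M$ extends, uniquely up to unique
isomorphism, to a system $M^\Sigma$ on each cone $\Sigma$ containing $\alpha$. For
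$\Sigma_1\subset\Sigma_2$ the system $M^{\Sigma_2}$ restricts canonically to
$M^{\Sigma_1}$.

Locally, every finite set of sections of $\cC$ lies in a cone. So for any $\beta$
the modules $M^\Sigma_\beta$, with $\alpha,\beta\in\Sigma$, are defined on a
covering. Two of them are locally identified by means of a cone containing both
cones. The identification does not depend on this third cone, as any two choices
locally lie in a fourth one. The same argument gives the cocycle condition. Thus
the $M^\Sigma_\beta$ glue to a module $M_\beta$. The structure maps glue in the same
way, and their associativity can be checked in a cone. By the same uniqueness,
every morphism $M_\alpha\to N_\alpha$ between components of two objects of
$\cQ^\cC(U)$ extends to a unique morphism $M\to N$.
\end{proof}

We define $\cQ_{X/R}$ to be the stack $\cQ$ in setting (I), and $\cQ_{X,h}$ to be
the stack $\cQ$ in setting (II). The definition involves no choices, so both are
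functorial for \'etale morphisms. Proposition \ref{local} gives the local
descriptions in Theorems \ref{main} and \ref{family}.

The sheaves $\cK_{\alpha\beta}$ and their composition commute with a base change
$R\to R_1$. Evaluation on charts that come from $X$ therefore defines a functor
from the stack attached to $X\otimes_RR_1$ to $R_1$-modules in $\cQ$. It is an
equivalence on affine charts by Lemma \ref{qcoh}, hence everywhere.

If $h=0$, then each $\cK_{\alpha\beta}$ is $\cO_U$ and composition is
multiplication. This is Theorem \ref{family}(i). If $h=1$ and $X$ is given over
$R$, the reductions of charts of $X$ form a sufficient sheaf of charts of $X_0$. A
pair of charts on $U\to X$ supplies lifts of $S_{\alpha\beta}$ and
$\Delta_{\alpha\beta}$, and $U$ itself is the lift of its reduction in any
coordinates. So the sheaves $\cK_{\alpha\beta}$ and their composition are the same
in the two settings. We get a functor $\cQ_{X_0/R}\to\cQ_{X,1}$, which is an
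equivalence by Proposition \ref{local}. This is Theorem \ref{family}(iii).

\section{Gaussian integrals over $\bZ[\frac12]$}\label{Sgauss}
This section is devoted to the proof of Proposition \ref{key}. We first construct
the integral over an arbitrary $\bZ[\frac12]$-algebra $B$, with $h$ a formal
variable, and then show that $h$ can be specialized.

\subsection{Definition of the integral.}
Let $Q=\frac12u^tAu$ with $A$ symmetric and invertible. Define
$\av{\,\cdot\,}_Q\colon B[[u]]\to B[[h]]$ by Wick's rule. Monomials of odd degree
go to zero, and
$$\av{u_{i_1}\cdots u_{i_{2r}}}_Q=(-h)^r\sum\prod_{\{a,b\}}(A^{-1})_{i_ai_b},$$
the sum being over all partitions of $\{1,\dots,2r\}$ into pairs $\{a,b\}$. This
rule is invariant under linear substitutions, is multiplicative for orthogonal sums
of forms, and gives (c). It also gives
$\av{h\partial_ia+a\partial_iQ}_Q=0$. It is convenient to write
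$\av{a\,du}_Q=\av a_Q$ for top forms. The last identity then reads
\begin{equation}\label{stokes}
\av{h\,d\zeta+dQ\wedge\zeta}_Q=0\qquad\text{for all $(N-1)$-forms $\zeta$.}
\end{equation}

\begin{lm}\label{morse}
Let $\Phi$ be a Morse series with quadratic part $Q$.
\begin{itemize}
\item[(i)] There is a substitution $g(u)\equiv u\bmod(u)^2$ with $\Phi\circ g=Q$.
If $\Phi\equiv Q$ modulo an ideal of $B$, then $g$ can be chosen congruent to the
identity modulo this ideal.
\item[(ii)] The series $\av{g^*(a\,du)}_Q$ does not depend on the choice of $g$.
\end{itemize}
\end{lm}
\begin{proof}
The derivatives $\partial_iQ$ generate the ideal $(u)$. Write the lowest
homogeneous component of $\Phi-Q$ as $\sum b_i\partial_iQ$. The substitution
$u\mapsto u-b$ removes it and introduces only terms of higher degree. Iteration
gives (i).

For (ii) we must show that $\av{g^*\mu}_Q=\av\mu_Q$ whenever $g\equiv u\bmod(u)^2$
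preserves $Q$. First let $B$ be a $\bQ$-algebra. Then $g^*=\exp(L_\xi)$ for a vector
field $\xi$ vanishing to second order, and $\xi(Q)=0$. Hence
$g^*\mu-\mu=d\iota_\xi\mu_1$, where $\mu_1=\sum_jL_\xi^j\mu/(j+1)!$. As
$dQ\wedge\iota_\xi\mu_1=\xi(Q)\mu_1=0$, formula (\ref{stokes}) yields
$h\av{g^*\mu-\mu}_Q=0$, which is the claim. It follows for every torsion-free $B$.

In general, choose a surjection $\widetilde B\to B$ from a torsion-free
$\bZ[\frac12]$-algebra over which $Q$ lifts to a nondegenerate form $\widetilde Q$.
Lift $g$ to a substitution $\tilde g\equiv u\bmod(u)^2$. Applying (i) to
$\widetilde Q\circ\tilde g$, we can correct $\tilde g$ to a lift of $g$ that
preserves $\widetilde Q$. The claim over $\widetilde B$ now implies the claim over
$B$.
\end{proof}

We put $\av a_\Phi=\av{g^*(a\,du)}_Q\in B[[h]]$ with $g$ as in the lemma. This
commutes with ring homomorphisms. Both assertions of (b) follow from Lemma
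\ref{morse}(ii), the linear invariance of Wick's rule, and (\ref{stokes}).

We shall also need to normalize the quadratic part in a family. If $A_0$ and $A$
are symmetric, $A_0$ is invertible, and $A\equiv A_0$ modulo an ideal for which the
base ring is complete, then the matrix $T=(A_0^{-1}A)^{-1/2}$ satisfies
\begin{equation}\label{T}
T^tAT=A_0,\qquad \det T=(\det A/\det A_0)^{-1/2}.
\end{equation}
Indeed, $T^tA=AT$, because the same relation holds for every power of $A_0^{-1}A$.

\subsection{The Fubini formula.}
Let us prove (d). The substitution $u\mapsto c(v)+u$ has Jacobian $1$, so we may
assume that $c=0$. Then $\Phi=\Phi_v(u)+\Psi(v)$, and the assertions on Hessians are
clear. Let $Q_1$ be the quadratic part of $\Phi_v$ at $v=0$. By (\ref{T}) and Lemma
\ref{morse}(i) over $B[[v]]$, there is a substitution $g_v(u)$ fixing $u=0$, with
$$\Phi_v\circ g_v=Q_1,\qquad J_{g_v}(0)=(H(v)/H(0))^{-1/2}.$$
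Put $b=a(g_v(u),v)J_{g_v}$. By (b) over $B$, the left side of (d) is
$\av b_{Q_1+\Psi}$. By (b) over $B[[v]]$, the right side is
$\langle\av b_{Q_1}\rangle_\Psi$. After a substitution in $v$ that makes $\Psi$
quadratic, the two agree by multiplicativity of Wick's rule.

\subsection{Convergence.}
\begin{lm}\label{conv}
The coefficient of $h^r$ in $\av a_\Phi$ is divisible by $\lfloor r/N^2\rfloor!$.
It vanishes if $a\in(u)^{2r+1}$.
\end{lm}
\begin{proof}
We may assume that $\Phi=Q$. Only monomials $u^l$ of degree $2r$ contribute. Sort
the partitions in Wick's rule by the numbers $n_{ij}=n_{ji}$ of pairs that join a
factor $u_i$ with a factor $u_j$. These satisfy
$l_i=2n_{ii}+\sum_{j\neq i}n_{ij}$. Partitions with the same $n_{ij}$ contribute
equally, and their number is
$$l!\Big/\Big(2^{\sum_in_{ii}}\prod_{i\leq j}n_{ij}!\Big).$$
Now $l_i!$ is divisible by $(n_{ii}!)^2\prod_{j\ne i}n_{ij}!$, so $l!$ is divisible
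by the square of $\prod_{i\leq j}n_{ij}!$. Hence the number above is divisible in
$\bZ[\frac12]$ by $\prod_{i\leq j}n_{ij}!$. Since $\sum_{i\leq j}n_{ij}=r$, one of
the $n_{ij}$ is at least $r/N^2$.
\end{proof}

Consequently, if $B$ is $p$-adically complete, we can substitute any element of $B$
for $h$. If $p^mB=0$, then $\av a_\Phi$ is a polynomial in $h$ of degree bounded in
terms of $p^m$ and $N$, and the identities (b), (c), (d) specialize. The map is
surjective, because we can choose $a$ with $g^*(a\,du)=du$. The remaining assertions
of (a) are clear from Lemma \ref{conv} and Wick's rule.

\subsection{Changing the phase by a multiple of $p$.}
Let us prove (e). Both sides make sense over any $p$-adically complete ring. Lifting
the coefficients of $a$, $\Phi$ and $f/p$, we may assume that $B$ is $p$-adically
complete and torsion-free. Let $B_1$ be the $p$-adic completion of $B[\tau]$, and
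put $F_\tau=\Phi+\tau f$. This series has a unique critical point
$c_\tau\in(pB_1)^N$. Let $Q$ be the quadratic part of $\Phi$. By (\ref{T}) and Lemma
\ref{morse}(i), there is a substitution over $B_1$
$$g_\tau(u)=c_\tau+T_\tau u+\cdots\qquad\text{with}\qquad
F_\tau\circ g_\tau=F_\tau(c_\tau)+Q,$$
where $T_\tau$ is the matrix (\ref{T}) for the Hessians of $\Phi$ at $0$ and of
$F_\tau$ at $c_\tau$. Consider the top form
$$\mu_\tau=\exp(F_\tau(c_\tau))\cdot g_\tau^*\big(a\exp((1-\tau)f)\,du\big).$$
By (b) and (\ref{T}), the values of $\av{\mu_\tau}_Q\in B_1$ at $\tau=0$ and at
$\tau=1$ are the left and the right side of (e). As $B$ is torsion-free, it suffices
to show that $\partial_\tau\av{\mu_\tau}_Q=0$.

Let $\xi=(\partial_ug_\tau)^{-1}\partial_\tau g_\tau$, so that
$\partial_\tau(g_\tau^*\mu)=L_\xi g_\tau^*\mu$ for every form $\mu$ independent of
$\tau$. Differentiating the equation for $g_\tau$, we find
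$$g_\tau^*f+\xi(Q)=\partial_\tau\big(F_\tau(c_\tau)\big).$$
Therefore
$$\partial_\tau\mu_\tau
=L_\xi\mu_\tau+\big(\partial_\tau(F_\tau(c_\tau))-g_\tau^*f\big)\mu_\tau
=d\iota_\xi\mu_\tau+dQ\wedge\iota_\xi\mu_\tau .$$
By (\ref{stokes}) with $h=1$, this form has integral zero. Since $Q$ does not depend
on $\tau$, this proves (e).

\subsection{The integral as a residue.}
It remains to prove (f). Put $B_2=B[u]/(u_1^p,\dots,u_N^p)$. The kernel of $d$ on
$B_2$ is $B$, so $e_\Phi$ is unique if it exists. Hence the statement is Zariski
local on $B$.

Every substitution $g$ fixing the origin acts on $B_2$. The element $\tp(a)$ is the
value at the origin of the Cartier operator applied to $a\,du$. By functoriality of
this operator \cite[Theorem 7.2]{katz},
$$\tp\big((a\circ g)J_g\big)=J_g(0)^p\,\tp(a).$$
Also $H_{\Phi\circ g}=J_g(0)^2H_\Phi$. Together with (b), this shows that (f) for
$\Phi$ is equivalent to (f) for $\Phi\circ g$. So we may assume that $\Phi$ is a
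diagonal quadratic form, and then, by multiplicativity, that $N=1$ and
$\Phi=bu^2/2$.

Put $s=(p-1)/2$. Then $e_\Phi=\sum_{j\leq s}(bu^2/2)^j/j!$. Both sides of (f) vanish
on odd powers of $u$. We have $\av{u^{2r}}_\Phi=(-b)^{-r}(2r-1)!!$, which is zero for
$r>s$. For $r\leq s$, using that $s=-\frac12$ in $\bF_p$, we get
$$\tp(u^{2r}e_\Phi)=\frac{(b/2)^{s-r}}{(s-r)!}
=\frac{b^s}{2^ss!}\,\Big(\frac2b\Big)^r\prod_{i=0}^{r-1}(s-i)
=\frac{b^s}{2^ss!}\,(-b)^{-r}(2r-1)!!\,.$$
This is (f) with $\lambda=(2^ss!)^{-1}$, and Proposition \ref{key} is proved.

\section{The reduction modulo $p$}\label{Smodp}
In this section we prove Theorem \ref{main}(ii) and Theorem \ref{family}(ii). For
invertible $h$, dividing $\theta$, the torsor coordinate and all $y_\alpha$ by $h$
reduces the second statement to the first, by Proposition \ref{key}(a) and (b). So
we assume that $pR=0$ and $h=1$.

There is now nothing to lift. Each $\cK_{\alpha\beta}$ has a distinguished
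generator, by which we identify it with $\cO_U$. Write $\cO'\subset\cO_U$ for the
structure sheaf of $U'$. Sections of $\cO'$ have constant Taylor expansions modulo
the $p$-th powers of the variables. By Proposition \ref{key}(f), composition is
therefore $\cO'$-bilinear, and the stack $\cQ$ is $\cO_{X'}$-linear.

\subsection{Polarized sections.}
Locally on $X'$ the Azumaya algebra $\cD_{X,[\eta]}$ has a splitting module $L$,
that is, a line bundle on $X$ with connections $\nabla^\eta$ as in (\ref{Deta}); see
\cite{bmr}. Any two splitting modules are locally isomorphic, and their
automorphisms are the units of $\cO'$. We shall attach to $L$ an object of $\cQ$,
following the usual recipe of geometric quantization.

For a chart $\alpha$ let $\nabla^\alpha=\nabla^{y_\alpha\cdot dx_\alpha}$, and let
$\overline\nabla{}^\alpha$ be the connection on $L^{-1}$ dual to
$\nabla^{-x_\alpha\cdot dy_\alpha}$. Let $E_\alpha\subset L$ be the sheaf of sections
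that are $\nabla^\alpha$-flat along the fibers of $x_\alpha$. Let
$\overline E_\alpha\subset L^{-1}$ be the sheaf of sections that are
$\overline\nabla{}^\alpha$-flat along the fibers of $y_\alpha$.

By (\ref{Deta}) the $p$-curvature vanishes along these fibers. By Cartier descent
\cite[Theorem 5.1]{katz}, $E_\alpha$ is an invertible $\cO'[x_\alpha]$-module whose
extension of scalars to $\cO_U$ is $L$. Similarly, $\overline E_\alpha$ is an
invertible $\cO'[y_\alpha]$-module which induces $L^{-1}$. Both are locally free of
rank $p^n$ over $\cO'$.

If $\alpha$ and $\beta$ are transversal, then
$\cO_U=\cO'[x_\alpha]\otimes_{\cO'}\cO'[y_\beta]$. Hence we have an isomorphism
$$\iota_{\alpha\beta}\colon E_\alpha\otimes_{\cO'}\overline E_\beta\iso
\cK_{\alpha\beta},\qquad
s\otimes\bar s\longmapsto s\bar s\,\Delta_{\alpha\beta}^{(p-1)/2}.$$
By (\ref{Deta}) and (\ref{dS}), for arbitrary sections $s$ of $L$ and $\bar s$ of
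$L^{-1}$,
\begin{equation}\label{leibniz}
d(s\bar s)+s\bar s\,dS_{\alpha\beta}
=(\nabla^\alpha s)\,\bar s+s\,\overline\nabla{}^\beta\bar s .
\end{equation}

\subsection{Comparison with the composition of kernels.}
\begin{lm}\label{pairing}
For every chart $\beta$ there is a perfect $\cO'$-bilinear pairing
$(\ ,\ )_\beta\colon\overline E_\beta\times E_\beta\to\cO'$ with the following
property. If $\alpha,\beta,\gamma$ are pairwise transversal, then
\begin{equation}\label{matrixunits}
\iota_{\alpha\beta}(s_1\otimes\bar s_1)\circ\iota_{\beta\gamma}(s_2\otimes\bar s_2)
=(\bar s_1,s_2)_\beta\cdot\iota_{\alpha\gamma}(s_1\otimes\bar s_2).
\end{equation}
\end{lm}
\begin{proof}
We use the notation (\ref{phase}) and compute modulo the $p$-th powers of the
variables $u_i,v_i$. Let $a_1(v)$ be the expansion of $s_1\bar s_1$ in $y_\beta$ at
fixed $x_\alpha$. Let $a_2(u)$ be the expansion of $s_2\bar s_2$ in $x_\beta$ at
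fixed $y_\gamma$. A series with constant term $1$ has $p$-th power $1$, so
$$\hat\Delta^{(p-1)/2}\big(\hat\Delta/\hat\Delta(0)\big)^{1/2}
=\hat\Delta(0)^{(p-1)/2}.$$
Thus the left side of (\ref{matrixunits}) is
$(\Delta_{\alpha\beta}\Delta_{\beta\gamma})^{(p-1)/2}\av{a_1a_2}_\Phi$. By Lemma
\ref{hess} and Proposition \ref{key}(f), it equals
\begin{equation}\label{residue}
\lambda_1\,\Delta_{\alpha\gamma}^{(p-1)/2}\,\tp(a_1a_2e_\Phi),
\end{equation}
where $\lambda_1\in\bF_p^*$ depends only on $n$. Put $e_\phi=e_\Phi|_{u=0}$ and
$e_\psi=e_\Phi|_{v=0}$. Then $de_\phi=e_\phi d\phi$ and $de_\psi=e_\psi d\psi$, so by
uniqueness $e_\Phi=e_\phi e_\psi e_{-u\cdot v}$.

We claim that $a_1e_\phi=s_1\cdot\bar\pi(\bar s_1)$, where $\bar\pi(\bar s_1)$ is a
truncated polynomial in $v$ with coefficients in $L^{-1}$ which depends only on
$\beta$ and $\bar s_1$. Let $\partial_i$ be the derivative in $y_{\beta,i}$ at fixed
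$x_\alpha$. For different $\alpha$ these vector fields differ by fields tangent to
the fibers of $y_\beta$. So the operators
$T_i=\overline\nabla{}^\beta_{\partial_i}$ on $\overline E_\beta$ do not depend on
$\alpha$. Taking $\alpha=\beta$, we see that they preserve $\overline E_\beta$. By
(\ref{leibniz}),
$$(\partial_i+x_{\beta,i})(s_1\bar s_1)=s_1\,T_i\bar s_1 .$$
The expansion in $v$ of the function $x_{\beta,i}=\partial_iS_{\alpha\beta}$ is
$x_{\beta,i}+\partial_{v_i}\phi$. Hence, for fixed $s_1$, the map
$\bar s_1\mapsto a_1e_\phi$ intertwines $T_i$ with $\partial_{v_i}+x_{\beta,i}$,
where $x_{\beta,i}$ is now a constant. The value of $a_1e_\phi$ at $v=0$ is
$s_1\bar s_1$. It follows that
$$\partial_v^l(a_1e_\phi)(0)
=s_1\sum_{j\leq l}\binom lj(-x_\beta)^{l-j}\,T^j\bar s_1 .$$
A truncated polynomial is determined by its derivatives at the origin, so the claim
is proved. Symmetrically, $a_2e_\psi=\pi(s_2)\cdot\bar s_2$, where $\pi(s_2)$ depends
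only on $\beta$ and $s_2$. Now (\ref{residue}) gives (\ref{matrixunits}), with the
$\cO'$-bilinear pairing
$$(\bar s_1,s_2)_\beta=\lambda_1\tp\big(\bar\pi(\bar s_1)\,\pi(s_2)\,
e_{-u\cdot v}\big)\in\cO_U .$$

Next we show that $b=(\bar s_1,s_2)_\beta$ lies in $\cO'$. Take
$\alpha=\beta=\gamma$. By Proposition \ref{morita}(ii) and (\ref{leibniz}),
$y_i\circ(s\bar s)=(\nabla^\beta_{\partial/\partial x_i}s)\,\bar s$ for
$s\in E_\beta$ and $\bar s\in\overline E_\beta$. Compose both sides of
(\ref{matrixunits}) with $y_i$ on the left. By associativity the left side becomes
$b\,(\nabla^\beta_{\partial/\partial x_i}s_1)\bar s_2$. The right side becomes the
same expression plus $(\partial b/\partial x_i)\,s_1\bar s_2$. Since $s_1\bar s_2$
may be taken invertible, $\partial b/\partial x_i=0$. Composition with $x_i$ on the
right gives $\partial b/\partial y_i=0$. Hence $b\in\cO'$.

Finally, write $1=\sum_j\iota_{\beta\beta}(s_j\otimes\bar s_j)$ locally. Then
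(\ref{matrixunits}) shows that $s=\sum_j(\bar s_j,s)_\beta\,s_j$ for all
$s\in E_\beta$. So the map from $\overline E_\beta$ to the dual of $E_\beta$ is
surjective. As the ranks are equal, the pairing is perfect.
\end{proof}

\subsection{End of the proof.}
By Lemma \ref{pairing} we have isomorphisms
$\cK_{\alpha\beta}\cong{\mathcal H}om_{\cO'}(E_\beta,E_\alpha)$ compatible with
composition. In other words, $E(L)=(E_\alpha)$ is an object of $\cQ$, and it splits
each $\cA_\alpha$ as an Azumaya algebra over $\cO'$. By Proposition \ref{local} and
Morita theory, the functor
$$\Mod(\cD_{X,[\eta]})\longrightarrow\cQ,\qquad
M\longmapsto E(L)\otimes_{\cO'}{\mathcal H}om_{\cD_{X,[\eta]}}(L,M),$$
is an equivalence wherever $L$ is defined. An isomorphism of splitting modules
induces an isomorphism of these functors. An automorphism $f\in\cO'^*$ of $L$ acts by
$f$ on the first factor and by $f^{-1}$ on the second, hence trivially. Therefore the
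functors attached to different $L$ are canonically isomorphic, and they glue to the
equivalence of Theorem \ref{main}(ii).

\section{Crystals, Lagrangians and the Weyl algebra}\label{Sapplications}
In this section we prove Theorem \ref{main}(iii), Theorem \ref{lagr} and the
corollaries. We work in setting (I).

\subsection{Cotangent bundles.}
Let $X=\bT^*_Y$. \'Etale coordinates $x$ on $U\to Y$ give a chart $\alpha=(x,y,0)$ on
$\bT^*_U$, where $y$ are the dual coordinates on the fibers. The corresponding lift
is $U_x\times\bA^n$. By (\ref{star}), the map $f(x)y^l\mapsto f\partial^l$ identifies
the direct image of $\cA_\alpha$ on $U$ with $D_{U_x}$.

Let $\beta=(x',y',0)$ be a second chart of this kind. It is transversal to $\alpha$,
and
$$S_{\alpha\beta}=x'\cdot y',\qquad
\Delta_{\alpha\beta}=\det(\partial x'/\partial x).$$
Let $g\colon U_x\to U_{x'}$ be a lift of the identity. Write $g(x)$ for the tuple
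$g^*x'$ and $J_g$ for its Jacobian determinant. With $e=(p^m+1)/2$, set
$$\kappa_g=J_g^{-e}\cdot\big(J_g^{1/2}\,e^{g(x)\cdot y'}\big)\in\cK_{\alpha\beta},$$
where the expression in parentheses is a generator as in \S\ref{osc}.

The phase of $\kappa_g$ is linear in $y'$, and its other factors do not involve $y'$.
So (\ref{delta}) applies to any composition $\kappa_g\circ k_2$, and shows that it
amounts to substituting $g(x)$ for $x'$ in $k_2$ and multiplying by the factors
$J_g^{-e}$ and $J_g^{1/2}$. In particular,
$$\kappa_g\circ\kappa_{g'}=\kappa_{g'g},\qquad
\kappa_g\circ f=(g^*f)\circ\kappa_g\quad(f\in\cO_{U_{x'}}),\qquad
\kappa_g\circ y'_j=y'_j\,\kappa_g .$$
Since $e=\frac12$ in $R$, Proposition \ref{morita}(ii) gives
$$y_i\circ\kappa_g=\partial_{x_i}\kappa_g
=\sum_j(\partial_ig_j)\circ\kappa_g\circ y'_j .$$
This is the chain rule. So conjugation by $\kappa_g$ is the isomorphism
$g^*\colon D_{U_{x'}}\iso D_{U_x}$.

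Suppose that $x'=x$ and $g(x)=x+\delta$. Then $J_g\equiv1\bmod p$, so its binomial
square root has $p^m$-th power $1$ and therefore equals $J_g^e$. By
(\ref{relations}), $\kappa_g$ is the element $\exp(\delta\cdot y)$ of $\cA_\alpha$,
which corresponds to the operator $\sum_l\delta^l\partial^l/l!$.

Now let $M\in\cQ_{X/R}(X)$. Let $M_x$ be the direct image of $M_\alpha$ on $U$, and
let $\epsilon_g$ be the action of $\kappa_g$. We have just checked that these data
form a crystal in the sense of \S\ref{intro.crys}. The resulting functor is a
morphism of stacks on the \'etale site of $Y$. If $Y$ is affine and has coordinates
$x$, both categories are identified with modules over $\Gamma(D_{Y_x})$, by
Proposition \ref{local} and Lemma \ref{qcoh}. So the functor is an equivalence. This
completes the proof of Theorem \ref{main}.

\subsection{Exact Lagrangians.}
Let us prove Theorem \ref{lagr}. By Lemma \ref{generic}, the charts adapted to
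$\Lambda$ form a sufficient sheaf. So by Proposition \ref{local} it is enough to
define $M_\Lambda$ on these charts.

Assume first that $\cN$ has a generator, and let $\rho\in\Omega^n_\Lambda$ be its
square. For an adapted chart $\alpha$ on $U$ put $\Lambda_U=\Lambda\times_XU$, and
define functions on $\Lambda_U$ by
$$S_\alpha=t_\alpha-\sigma,\qquad
\Delta_\alpha=\rho\,/\,\textstyle\bigwedge dx_\alpha .$$
Then $dS_\alpha=y_\alpha\cdot dx_\alpha$. Let $M_\alpha$ be the direct image on $U$
of $\Osc(x_\alpha,S_\alpha,\Delta_\alpha)$. For transversal adapted charts
$\alpha,\beta$, and sections $k_1\in\cK_{\alpha\beta}$, $s\in M_\beta$, set
$$k_1\circ s=\int_Ck_1(x_\alpha,y_\beta)\,e^{-x_\beta\cdot y_\beta}\,s(x_\beta)\;
dx_\beta\,dy_\beta ,$$
where $C$ is the diagonal copy of $\Lambda_U$ in $U\times\Lambda_U$.

We check that this lies in $M_\alpha$. The derivatives of the phase in $x_\beta$ and
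$y_\beta$ vanish on $C$, and its value there is
$S_{\alpha\beta}-x_\beta\cdot y_\beta+S_\beta=S_\alpha$. Put
$A_1=\partial^2_{y_\beta}S_{\alpha\beta}$ and $A_2=\partial^2_{x_\beta}S_\beta$. On
$\Lambda_U$ we have
$$dy_\beta=A_2\,dx_\beta,\qquad dx_\beta=A_1\,dy_\beta+G\,dx_\alpha,$$
where $G$ is the mixed Hessian of $S_{\alpha\beta}$, so that
$\det G=\Delta_{\alpha\beta}$. Hence
$H\bigwedge dx_\beta=\Delta_{\alpha\beta}\bigwedge dx_\alpha$ with
$H=\det(1-A_1A_2)$. Thus $H$ is invertible, $C$ is critical, and
$\Delta_{\alpha\beta}\Delta_\beta/H=\Delta_\alpha$, as required.

The action is associative by Lemma \ref{fubini}(ii), applied on
$U\times U\times\Lambda_U$ as in the proof of Proposition \ref{morita}(i). It is
unital by (\ref{delta}). The argument of Lemma \ref{qcoh} shows that it is bilinear
over $W_m(\cO_{U_1})$ and that $M_\alpha$ is quasi-coherent over this sheaf of rings,
hence over $\cA_\alpha$. We have obtained an object of $\cQ_{X/R}$.

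If the generator of $\cN$ is multiplied by a unit $f$, then $\Delta_\alpha$ is
multiplied by $f^2$. Identify the two versions of $M_\alpha$ by
$$(\tilde f^2\widetilde\Delta)^{1/2}e^{\widetilde S}\longmapsto
\tilde f\cdot\widetilde\Delta^{1/2}e^{\widetilde S}.$$
By (\ref{relations}) this does not depend on the lifts. By (\ref{integral}) it
commutes with integration, and it is multiplicative in $f$. So the objects
constructed from local generators of $\cN$ glue to an object $M_\Lambda$, which
clearly commutes with base change.

In an adapted chart, $M_\alpha$ is a line bundle on a smooth $R$-scheme, so it is
flat over $R$. Its reduction modulo $p$ is a line bundle on $\Lambda_U$, on which
$\cO'$ acts by multiplication, by Proposition \ref{key}(f). So the reduction is a
vector bundle of rank $p^n$ on $\Lambda'_U$. Locally, any chart is transversal to an
adapted one. Tensoring with $\cK_{\alpha\beta}$ preserves flatness, and by Lemma
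\ref{pairing} it preserves the stated property of the reduction. Theorem \ref{lagr}
follows.

\subsection{Proofs of the corollaries.}
Corollary \ref{cor.crys} is immediate from Theorem \ref{main}(iii), since the given
isomorphism extends to an isomorphism of exact symplectic varieties.

\begin{proof}[Proof of Corollary \ref{cor.affine}]
Let $G_1\in\cQ_{X/k}(X)$ correspond to the free $\cD_{X,[\eta]}$-module of rank one.
In each chart it is locally projective of finite type. Suppose that it has been
lifted to an object $G_m$ of $\cQ_{X/W_m}(X)$ with the same property. Idempotents
lift along nilpotent ideals, so locally $G_m$ has such a lift to $W_{m+1}$, and any
two lifts are locally isomorphic. The lifts thus form a gerbe banded by the additive
sheaf of endomorphisms of $G_1$, which is coherent on the affine scheme $X'$. Hence a
global lift $G_{m+1}$ exists, it is unique up to isomorphism, and every endomorphism
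of $G_m$ lifts to it. The algebra $\varprojlim\operatorname{End}(G_m)^{op}$ is the
required lift.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor.weyl}]
Let $X=\bA^{2n}_k$, so that $\cQ_{X/W_m}(X)=\Mod(A_n(W_m))$. Since $k$ is perfect,
the automorphism of $X'$ induced by $\varphi$ is the Frobenius twist of an
automorphism of $X$. By hypothesis the latter extends to an automorphism of
$(X,P,\theta)$. Theorem \ref{main} then gives a compatible system of invertible
$A_n(W_m)$-bimodules $B_m$, such that $B_1$ induces the same automorphism of the
center as $\varphi$.

As $A_n(k)$ is an Azumaya algebra, $B_1$ differs from the bimodule attached to
$\varphi$ by a line bundle on $X'$, and this line bundle is trivial. So $B_1$ has an
element $b_1$ which generates it freely on either side and satisfies
$b_1a=\varphi(a)b_1$. Choose compatible lifts $b_m\in B_m$. The module $B_m$ is
projective on either side, so $b_m$ again generates it freely on either side. The
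equations $b_ma=\varphi_m(a)b_m$ define compatible automorphisms $\varphi_m$ of
$A_n(W_m)$, and their limit lifts $\varphi$.
\end{proof}

\end{document}
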